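# Spectral gaps and Yang-Baxter relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify subfactor planar algebras of large index by a spectral condition. No generators, relations or dimension bounds are assumed. Suppose the 2-boxes are quantitatively far from those of a composition of subfactors. Then either the planar algebra has property (T) with a uniform constant, or it agrees to high depth with a member of a short list. The list consists of the Temperley-Lieb, partition, HOMFLY-PT and BMW planar algebras, Liu's sequence, and their bosonic and fermionic even analogues. In particular, the Yang-Baxter relation is forced by a small spectral gap.

## 1. Introduction

This paper has three purposes. (1) We characterize the classical centralizer algebras intrinsically, and find Liu's algebra among them. (2) We obtain the Yang-Baxter relation and Thurston's relation as conclusions, where earlier classifications assumed them. (3) We give a method that turns an almost invariant annular vector into exact skein relations.

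### 1.1. Centralizer algebras

Schur-Weyl duality attaches a family of diagram algebras to each of the series $S_N$, $SU(N)$, $O(N)$, $Sp(2N)$, and to the corresponding quantum groups. Liu found a further family $\mathscr C^N$ [Liu15]. It belongs to the conformal inclusions of $SU(N)_{N\pm2}$ [EMK26]. He conjectured that other series of conformal inclusions have such algebras, and these were constructed by Edie-Michell and Snyder [EMS25] and by Bergquist [Ber26]. These constructions do not say where the list ends.

For groups, the classical series can be recognized from a nontrivial element close to the identity. Bochert showed that a doubly transitive group of large degree contains the alternating group if it has an element moving a small proportion of the points [Boc92]. Larsen's alternative says that an infinite closed subgroup of $O(N)$, $N\ge3$, contains $SO(N)$ if the centralizer of the tensor square is three dimensional [Kat04]. We prove a theorem of this kind for subfactors, where there is no group, braiding or fiber functor to start from.

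### 1.2. Skein theoretic classification

Bisch and Jones began to classify planar algebras generated by a 2-box by bounding the dimension of the 3-box space [BJ00, BJ03, BJL17]. Liu replaced the bound by the Yang-Baxter relation. Thurston's relation was treated in [JLR16], and triangle relations in [LL26].

Each of these results starts from a hypothesis that allows diagrams to be evaluated. We assume nothing about generators, and the box spaces may have any dimension.

### 1.3. Connections with other areas

The elements close to the identity are replaced by almost invariant vectors in annular representations [JR06, GJ16]. Their absence is property (T) in the sense of Popa and Vaes [PV15].

Deriving a global spectral gap from local data goes back to Garland and Żuk [Żuk03]. Vaes and Valvekens gave a sufficient condition of this kind for tensor categories [VV19]. Our criterion is different, and it comes with a list of exceptions. The use of inner products at the first branch point of the principal graph is due to Jones [Jon12].

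### 1.4. Definitions

Let $\mathscr P$ be an irreducible subfactor planar algebra with circle parameter $\delta$ [Jon99]. Let $tr$ be the unnormalized trace, $e$ the Jones projection in $\mathscr P_{2,\pm}$, and $\mathcal F$ the one-click rotation.

**Definition 1.1.** Put
$$\eta(\mathscr P)=\max\{\,\delta\,\|(1-e)\mathcal F(h)\|_\infty \;:\; h\in\mathscr P_{2,\pm},\ h\ge0,\ he=0,\ tr(h)=1\,\}.$$

This number measures primitivity. If there is a nontrivial intermediate subfactor, with biprojection $p$ [Bis94], then $h=(p-e)/(tr(p)-1)$ shows that $\eta\ge1$. A 2-supertransitive subfactor has $\eta=1/(\delta^2-1)$.

In general, let $k_\pm$ be the least trace of a nonzero projection under $1-e$ in $\mathscr P_{2,\pm}$. Since $tr(h^2)\le 1/k_\pm$ and $\mathcal F$ is unitary for the trace norm,
$$\eta\le \delta/\sqrt{k_+k_-}.\tag{1.1}$$

**Definition 1.2.** The *spectral gap* $\gamma(\mathscr P)$ is the infimum of $1-\mu/\delta$ over all $0<\mu<\delta$ such that $\mu^2$ is an eigenvalue of the double noncontractible circle on the weight zero space of a Hilbert affine $\mathscr P$-module. It is $1$ if there is no such $\mu$.

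At finite depth the numbers $\mu$ are the positive eigenvalues of the principal graph other than $\delta$. In general, $\gamma>0$ is equivalent to property (T) [PV15, GJ16].

### 1.5. Main results

**Theorem 1.3 (Classification).** *For every $\eta_0<1/3$ and every $m\geq 2$ there is $\varepsilon_0>0$ with the following property. Let $\mathscr P$ be an irreducible subfactor planar algebra with $\eta(\mathscr P)\le\eta_0$ and $\delta>1/\varepsilon_0$. Then either $\gamma(\mathscr P)\ge\varepsilon_0$, or $\mathscr P$ has a planar subalgebra $\mathscr Q$ with $\mathscr Q_{k,\pm}=\mathscr P_{k,\pm}$ for all $k\le m$, which is, up to duality and complex conjugation, one of the following:*

1. *the Temperley-Lieb planar algebra;*
2. *the planar algebra of $S_{N-1}\subset S_N$, so that $\delta^2=N$ is an integer;*
3. *the HOMFLY-PT planar algebra of quantum $SU(N)$;*
4. *a Birman-Murakami-Wenzl (BMW) planar algebra;*
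5. *Liu's planar algebra $\mathscr C^N$;*
6. *the fixed points in (3), (4) or (5) of an automorphism that changes the sign of the uncappable generator;*
7. *the even part of a planar superalgebra generated by one odd 2-box with a Yang-Baxter relation, or by one odd 3-box with Thurston's relation.*

Type (7) is defined precisely in §5.4. The types are summarized below.

| Type | First box space beyond Temperley-Lieb | Skein theory |
|---|---|---|
| BMW and $\mathscr C^N$ | 2 | Yang-Baxter relation |
| HOMFLY-PT | 3 | Thurston's relation |
| even part, odd 2-box | 3 | Yang-Baxter relation |
| even part, odd 3-box | 4 | Thurston's relation |
| $S_{N-1}\subset S_N$ | 4 | partitions |

Thus both $\mathscr C^N$ and its $\mathbb Z_2$ fixed points, which extend the $\mathbb Z_4$ near-group subfactor [Liu15, §9], stand beside the classical series.

The following consequence removes the dimension bound from the Bisch-Jones classification, in the stated range.

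**Corollary 1.4 (Yang-Baxter alternative).** *There are absolute constants $K$ and $\varepsilon_0>0$ with the following property. Suppose $\mathscr P$ is irreducible, $\dim\mathscr P_{2,\pm}\ge3$, and $k_+k_-\ge K\delta^2$. Then either $\gamma(\mathscr P)\ge\varepsilon_0$, or the 2-box space is three dimensional, has a Yang-Baxter relation, and generates a BMW planar algebra or $\mathscr C^N$, up to complex conjugation.*

The theorem has three limitations. We do not compute $\varepsilon_0$. Agreement is asserted only up to a given depth, which is unavoidable, as $SO(N)\subset O(N)$ shows. For type (7) we prove the skein relations, but we do not list their positive solutions. We expect these to come from the conformal inclusions in [EMS25, Ber26].

### 1.6. Organization of the paper

Section 2 introduces punctured diagrams, and Section 3 proves the basic estimates. Section 4 constructs a crossing at the first branch point. Section 5 derives the Yang-Baxter and Thurston relations, and Section 6 treats the symmetric groups. Section 7 completes the classification. Two computations of phases are placed in the Appendix.

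## 2. Preliminaries

### 2.1. Objects and boxes

We work in the unitary 2-category of projections of $\mathscr P$, and identify a projection with its range. Tensor products of objects are written by juxtaposition, with matching shadings understood. The letter $X$ denotes a single string of either shading, and $X^k$ an alternating product. The dimension of $Y$ is $d(Y)$.

The Jones projections are $e_i$, the Jones-Wenzl projections are $f_k$, and $\rho=\mathcal F^2$. We write $\|x\|^2=tr(x^*x)$, and $\|x\|_\infty$ for the operator norm.

A *box* is a morphism between tensor products, and its *legs* are the tensor factors. Bending legs preserves $\|x\|$. So a box may be viewed as a vector in $\hom(1,Y_1\cdots Y_r)$, with legs numbered clockwise. Consecutive legs of $x$ *lie in* a projection $p$ if attaching $p$ to them fixes $x$.

### 2.2. Two classification theorems

**Theorem 2.1** ([Liu15]). *A subfactor planar algebra generated by a three dimensional 2-box space with a Yang-Baxter relation is a Bisch-Jones planar algebra, a BMW planar algebra, or $\mathscr C^N$, up to complex conjugation.*

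If $w$ is the uncappable generator, there are two triangles with vertices $w$, one for each shading. The Yang-Baxter relation holds once each triangle is a combination of the other and of diagrams with fewer vertices [Liu15, §4]. Bisch-Jones planar algebras have intermediate subfactors.

An uncappable 3-box $w$ satisfies *Thurston's relation* if the following holds in both shadings. Let $D$ be the diagram of two vertices $w$ joined by two adjacent strings. Then $\rho(D)$ is a nonzero multiple of $D$ modulo diagrams with fewer vertices.

**Theorem 2.2** ([JLR16, Theorem 1.1]). *A subfactor planar algebra generated by a nontrivial 3-box with Thurston's relation is $E_6$ or the HOMFLY-PT planar algebra of quantum $SU(N)$.*

### 2.3. Punctured diagrams

Fix a Hilbert affine module and a unit vector $\xi_+$ of weight zero on which the double circle acts by $\mu^2$, where $0<\mu<\delta$. Put $\varepsilon=1-\mu/\delta$. Define $\xi_-$ by letting $\mu\xi_-$ be $\xi_+$ surrounded by one circle. Then $\xi_-$ is a unit vector, and surrounding it by a circle gives $\mu\xi_+$.

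Placing a puncture labelled $\xi_\pm$ in any region of a diagram gives a vector of the module. Morphisms act on such vectors by attachment. This action preserves adjoints and is bounded by the operator norm.

For an object $Y$, define
$$B_Y=(2\varepsilon)^{-1/2}\big(1_Y\text{ punctured on the right}-1_Y\text{ punctured on the left}\big).$$
Then
$$B_{YZ}=B_Y\otimes1+1\otimes B_Z,\qquad xB_Y=B_Zx\quad\text{for }x:Y\to Z.\tag{2.1}$$
On a tensor product, $B_i$ denotes $B$ on the $i$th factor.

For a box $x$, let $b_ix$ be obtained by bending all legs to the top and attaching $B$ to the $i$th leg. On an original top leg this is composition with $B$. On a bottom leg it is composition with $-B$. The terms telescope, so
$$\sum_i b_ix=0.\tag{2.2}$$

For a simple object $Z$, put $\psi(Z)=\|B_Z\|^2/d(Z)$. Then $\psi(1)=0$, $\psi(X)=1$ and $\psi(\overline Z)=\psi(Z)$. Let $I$ be an interval of legs, and let $p_Z$ be the isotypic projections of their product. By (2.1),
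$$\Big\|\sum_{i\in I}b_ix\Big\|^2=\sum_Z\psi(Z)\,\|p_Zx\|^2.\tag{2.3}$$

For a punctured morphism $a$ with source $Y$, put $\|a\|_\infty=\max_p\|ap\|/\|p\|$, over minimal projections $p\in\operatorname{End}(Y)$. Taking the partial trace of $xx^*$ onto $Y$ gives
$$\|(1\otimes a\otimes1)x\|\le\|a\|_\infty\|x\|.\tag{2.4}$$

### 2.4. Asymptotic notation

Suppose Theorem 1.3 fails for some $\eta_0$ and $m$. Then there is a sequence of planar algebras, none containing a subalgebra $\mathscr Q$ as in the theorem, with
$$\eta\le\eta_0,\qquad\delta\to\infty,\qquad\varepsilon\to0.$$
Let $n$ be least such that $\mathscr P_n$ is larger than Temperley-Lieb. Then $2\le n\le m$, and we may assume that $n$ is constant.

From now on all objects and boxes depend on the member of this sequence, and we pass to subsequences freely. A box has a fixed number of legs, each a summand of a fixed power of $X$. So the maps $b_i$ are uniformly bounded. We write $x\approx y$ for $\|x-y\|=o(\|y\|)$. We write $a\asymp b$ if $a/b$ and $b/a$ are bounded.

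**Definition 2.3.** The *correlation* of legs $i,j$ of a nonzero box $x$ is
$$c(i,j)=\operatorname{Re}\langle b_ix,b_jx\rangle/\|x\|^2.$$
The legs are *independent* if $c(i,j)\to0$. They are *joined* if $\|(b_i+b_j)x\|=o(\|x\|)$.

A box is a *pairing* if its legs are simple with $\psi\to1$, they are matched in joined pairs, and all other pairs are independent. Additional legs with $\psi\to0$ are allowed and ignored. A *crossing* is a pairing in which opposite legs are matched.

Correlations are linear combinations of the normalized quantities (2.3). So they are unchanged by rotations, adjoints and mirror images. They change by $o(1)$ when $x$ is replaced by $x'\approx x$.

By (2.2), a simple leg with $\psi\not\to0$ cannot be independent of all other legs. If it is independent of all but one, and the two legs have the same limit of $\psi$, then they are joined.

## 3. Estimates

Put $\eta'=\eta+\varepsilon/2$.

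**Lemma 3.1.** *If $Z\ne1$ is a simple summand of $X^2$, then $|\psi(Z)-2|\le2\eta'$.*

*Proof.* Let $p$ be a minimal projection onto $Z$. Then
$$\psi(Z)\,tr(p)=\|(B_1+B_2)p\|^2=2tr(p)+2\operatorname{Re}\langle B_1,B_2p\rangle.$$
In the inner product, close the second string and slide $B$ around the resulting arc, which changes its sign. This gives
$$\langle B_1,B_2p\rangle=-\langle\beta,\mathcal F^{\pm1}(p)\beta\rangle,$$
where $\beta$ is $B_X$ with both ends bent to one side. The direction of rotation is immaterial below, since $\mathcal F^2$ is a $*$-anti-automorphism of the 2-boxes.

Since $\|\beta\|^2=\delta$, there is $h\ge0$ with $tr(h)=1$ and $\langle\beta,y\beta\rangle=\delta\,tr(hy)$ for all 2-boxes $y$. Capping $\beta$ gives a vector of norm $(2\varepsilon)^{-1/2}(\delta-\mu)$. Hence $tr(he)=\varepsilon/2$.

The projection $e$ is central and minimal, so $h=\frac\varepsilon2e+h'$ with $h'\ge0$, $h'e=0$ and $tr(h')\le1$. Since $\delta\mathcal F(e)=1$, Definition 1.1 gives $|\langle B_1,B_2p\rangle|\le\eta'\,tr(p)$. ∎

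**Lemma 3.2.** *Let $Y$ be simple, let $p\in\operatorname{End}(YX)$ be a projection, and put $r=tr(p)/(\delta\,d(Y))$. Then*
$$\|pB_Xp\|^2\le(r+\eta')\,tr(p).$$
*The same holds for $XY$.*

*Proof.* We have $\|B_Xp-pB_X\|^2=2tr(p)-2\|pB_Xp\|^2$. The left side is (2.3) for the two rightmost legs of $p$. The component of $p$ on the unit summand of these legs is $r\cdot1$. By Lemma 3.1, the left side is at least
$$2(1-\eta')\|p-r\|^2=2(1-\eta')(1-r)\,tr(p).$$
The claim follows. ∎

**Proposition 3.3.** *Every simple summand $Z\ne1$ of $X^2$ has $d(Z)\asymp\delta^2$. Consequently $\eta\to0$.*

*Proof.* Let $p$ project onto $Z$. By (2.1), $(B_1+B_2)p=pB_1p+pB_2p$. Lemmas 3.1 and 3.2 give
$$2(1-\eta')\le\psi(Z)\le4(r+\eta').$$
So $r\ge(1-3\eta')/2$, which is bounded away from zero. Now apply (1.1). ∎

This is the only use of the constant $1/3$. For two adjacent legs $X$ of any box we now have
$$c(i,i+1)=-\|e_ix\|^2/\|x\|^2+o(1).\tag{3.1}$$

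**Lemma 3.4 (Commutants).** *Let $U$ be $X$, or a self-dual simple object such that $\psi\ge1$ on all nontrivial summands of $U^2$. Let $y:YU^k\to ZU^k$ satisfy $\|B_iy-yB_i\|=o(t)$ for each of the $k$ factors $U$. Then $y=y_0\otimes1+o(t)$ for some $y_0:Y\to Z$.*

*Proof.* Apply (2.3) to the two rightmost legs. The component of $y$ on the unit summand has the form $y'\otimes1$, and the rest is $o(t)$. Since the $b_i$ are bounded, $y'\otimes1$ still satisfies the hypothesis. Repeat with $y'$. ∎

**Lemma 3.5 (Branching).** *Let $Y$ and $Z\subset YX$ be simple. Along a subsequence, one of the following holds:*

- *$d(Z)\asymp\delta\,d(Y)$ and $\psi(Z)-\psi(Y)\to1$;*
- *$d(Z)\asymp d(Y)/\delta$ and $\psi(Z)-\psi(Y)\to-1$.*

*Proof.* Let $\iota:Z\to YX$ be an isometry. From $B_Y\iota=\iota B_Z-B_X\iota$ we get
$$\psi(Y)=\psi(Z)+1-2\operatorname{Re}\langle B_Z,\iota^*B_X\iota\rangle/d(Z).$$
If $r=d(Z)/(\delta\,d(Y))\to0$, the last term tends to zero by Lemma 3.2. So $\psi(Y)-\psi(Z)\to1$.

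By Frobenius reciprocity, $r'=d(Y)/(\delta\,d(Z))\to0$ likewise implies $\psi(Z)-\psi(Y)\to1$. Since $rr'=\delta^{-2}$, exactly one of $r,r'$ tends to zero along a suitable subsequence, and the other is bounded below. ∎

**Lemma 3.6.**

1. *For $j<n$ we have $\psi(f_j)\to j$, and legs lying in $f_j$ are pairwise independent.*
2. *If all adjacent pairs among $j$ consecutive legs $X$ of $x$ are independent, then $f_jx\approx x$.*
3. *If $n\ge4$, the outer two of any three consecutive legs $X$ are independent.*

*Proof.* (1) Let $U_0=1$, $U_1(t)=t$ and $U_{j+1}=tU_j-U_{j-1}$. A loop labelled $f_j$ around the puncture acts by $U_j(\mu)$. Hence
$$\psi(f_j)=\varepsilon^{-1}\big(1-U_j(\mu)/U_j(\delta)\big)\to j$$
by the mean value theorem. Apply (2.3) to all subintervals.

(2) This follows from (3.1) and Wenzl's recursion
$$f_{i+1}=f_i-\frac{\delta\,U_{i-1}(\delta)}{U_i(\delta)}\,f_ie_if_i,$$
whose coefficients are bounded.

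(3) The isotypic projections of all subintervals commute with $f_3$. So we may treat $f_3x$ and $(1-f_3)x$ separately. The first is covered by (1).

The range of $1-f_3$ is $X\oplus X$, so there $c(1,2)+c(2,3)+c(1,3)=-1$ by (2.3). Also $e_1+e_2\to1$ in norm on this range. Now (3.1) gives $c(1,3)\to0$. ∎

## 4. Crossings

### 4.1. Carrying legs

Let $\sigma$ be a partial isometry between tensor products, with initial projection $\pi$. Take a simple input leg $i$ and a simple output leg $j$ with the same positive limit of $\psi$. We say that $\sigma$ *carries* $i$ to $j$ if
$$\|(\sigma B_i-B_j\sigma)\pi\|_\infty\to0.$$
If every simple summand of $\pi$ has dimension $\asymp tr(\pi)$, it suffices that $i$ and $j$ be joined in $\sigma$.

**Lemma 4.1.** *Suppose $\pi x\approx x$. Then $\|\sigma x\|\sim\|x\|$. Up to $o(1)$, attaching $\sigma$ preserves all correlations among the carried legs and the untouched legs.*

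*Proof.* By (2.4), $b_j\sigma x\approx\sigma b_ix$. The vectors $b_j\sigma x$ and $b_ix$ have asymptotically equal norms, so $\pi b_ix\approx b_ix$. For an untouched leg $l$, the map $b_l$ commutes with $\pi$ and $\sigma$. The result follows because $\sigma$ is isometric on the range of $\pi$. ∎

**Lemma 4.2.** *Let $U$ be as in Lemma 3.4. Let $f\in\operatorname{End}(U^k)$ be a projection whose simple summands all have dimension $\asymp d(U)^k$. Suppose opposite legs are joined in every nonzero traceless $w\in\operatorname{End}(f)$.*

*Then $\dim\operatorname{End}(f)\le2$. If $f=p+q$ is a sum of two minimal projections, there is a traceless $w$ with $\|w-(p-q)\|_\infty\to0$.*

*Proof.* Let $w,w'$ be traceless with norm $\|f\|$. Their operator norms are bounded. Thus $w^*w'$ commutes with each $B_i$ up to $o(\|f\|)$. By Lemma 3.4 it is a scalar up to $o(\|f\|)$.

In particular $w^*w\approx1\approx ww^*$. If $w\perp w'$, the scalar tends to zero, and then $w'\approx ww^*w'=o(\|f\|)$. This is absurd, so the traceless elements span at most a line.

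Finally take $w=ap-bq$ with $a,b>0$. Then $w^2\approx1$ gives $a,b\to1$. ∎

### 4.2. The first branch point

Call a simple summand $E$ of $f_n$, in either shading, *thin* if $d(E)/\delta^n\to0$. Along a subsequence, either there is a thin summand, or all summands have dimension $\asymp\delta^n$.

**Proposition 4.3.** *Suppose all summands of $f_n$ have dimension $\asymp\delta^n$. Then $n\in\{2,3\}$. In each shading $f_n=p+q$ with $p,q$ minimal and inequivalent, and $v=p-q$ is a crossing.*

*Proof.* Since $f_n\subset f_{n-1}X$, Lemma 3.5 gives $\psi\to n$ on every summand. With Lemma 3.6(1), this shows that legs lying in $f_n$ are pairwise independent.

A traceless $w\in\operatorname{End}(f_n)$ is uncappable, because its partial traces are multiples of $f_{n-1}$. Thus any $n$ consecutive legs of $w$ lie in $f_n$. Each leg is then independent of all but the opposite one, so $w$ is a crossing. Lemma 4.2 gives $p$, $q$ and $v$.

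Suppose $n\ge4$, and consider $y=(1\otimes v)(v\otimes1)$ on $n+1$ strings. By Lemmas 3.6(2) and 4.1, $y$ is a pairing. It joins the bottom legs to the top legs, and bottom leg $1$ to top leg $3$.

Bottom leg $1$ and top legs $1,2,3$ are four consecutive legs whose adjacent pairs are independent. By Lemma 3.6(2) they lie asymptotically in $f_4$. So they are pairwise independent, a contradiction. ∎

**Lemma 4.4.** *Let $j\in\{2,3\}$ with $j<n$. Suppose there is a crossing $ZX^{j-1}\to X^j$ with $Z$ simple and $Z\not\cong X$. Then in each shading there is an invertible object $F$ with*
$$F^2\cong1,\qquad\psi(F)\to0,\qquad FX\cong XF\not\cong X,$$
*and there is a unitary $v:f_j\to Ff_j$ which is a crossing.*

*Proof.* Rotations and mirror images of the given box are crossings. We may therefore place $Z$ or $\overline Z$ at either end of the bottom row, for either shading of the top row. The top legs lie asymptotically in the simple object $f_j$. After projecting and rescaling, each such crossing is a coisometry onto $f_j$.

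Choose $w':X^{j-1}Z\to f_j$ and $w'':Z'X^{j-1}\to f_j$ with the same target, where $Z'$ is $Z$ or $\overline Z$. In the partial isometry $w'^*w''$, the two rightmost legs are joined. By (2.3), $ZX$ has a simple summand $F$ with $\psi(F)\to0$.

Take an isometry $\iota:Z\to FX$ and the coisometry $w:ZX^{j-1}\to f_j$. Put
$$v=(\iota\otimes1)w^*:f_j\to FX^j.$$
This isometry is a crossing, since $\psi(F)\to0$. So the projection $vv^*$ asymptotically commutes with each $B_i$. By Lemma 3.4 it is asymptotically a scalar. Its relative trace therefore tends to $1$, which means $d(F)\to1$.

A simple object of dimension less than $\sqrt2$ is invertible. Thus $F$ is invertible and $Z\cong FX$. Comparing dimensions shows that the range of $v$ is $Ff_j$.

The composite $(1_F\otimes v)v$ asymptotically commutes with each $B_i$. Lemma 3.4 gives a nonzero morphism $1\to F^2$.

The same argument for $\overline Z$ gives $F$ and $v$ in the other shading. Taking duals gives $Z\cong XF$. ∎

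**Proposition 4.5.** *Suppose $f_n$ has a thin summand $E$. Then $n\in\{3,4\}$. Either Lemma 4.4 applies with $j=n-1$, or the following holds.*

**(B)** *$n=4$, $E\cong\overline E$, $\psi(E)\to2$, and there is a unitary $u_E:EX\to f_3$ with $u_EB_E\approx(B_2+B_3)u_E$.*

*Proof.* By Proposition 3.3, $n\ge3$. By Lemma 3.5, $\psi(E)\to n-2$ and $d(E)\asymp\delta^{n-2}$.

Let $\iota:E\to f_n$ be an isometry. By Lemma 3.6(1), its top legs are pairwise independent, except possibly for legs $1$ and $n$. Since $\psi(E)\to n-2$, these two are joined.

*The case $n\ge5$.* Put $p=\iota\iota^*$. Its traceless part in $\operatorname{End}(f_n)$ is uncappable and is $\approx p$. The top and bottom legs numbered $2$ are the ends of an interval of four legs, so they are independent. Hence
$$\|pB_2p\|^2=\langle B_2p,pB_2\rangle=o(tr(p)).$$
But top leg $2$ is independent of the other top legs, so
$$\operatorname{Re}\Big\langle\sum_iB_ip,\;pB_2p\Big\rangle=\operatorname{Re}\Big\langle\sum_iB_ip,\;B_2p\Big\rangle\sim tr(p).$$
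This contradicts the Cauchy-Schwarz inequality.

*The case $n=3$.* Legs $1$ and $3$ of $\iota$ are joined, so $E$ is joined to leg $2$. Thus $\iota$ is a crossing with four legs. Also $E\not\cong X$, because $\hom(X,f_3)=0$. Lemma 4.4 applies.

*The case $n=4$.* Bend leg $4$ down and rescale. This gives a coisometry $u_E:EX\to f_3$ with
$$u_EB_X\approx B_1u_E,\qquad u_EB_E\approx(B_2+B_3)u_E.$$
If $E'$ is a thin summand of the same shading, Lemma 3.4 gives $u_{E'}^*u_E\approx y_0\otimes1$. Taking $E'=\overline E$ shows that $E\cong\overline E$. Taking $E'=E$ shows that $u_E^*u_E\approx1$. If $u_E$ is unitary, then (B) holds.

Otherwise, let $Z$ be a simple summand of the kernel of $u_E$. Then $d(Z)=o(\delta^3)$, so $\psi(Z)\to1$ by Lemma 3.5. Also $Z\not\cong X$, because $E$ is not a summand of $X^2$.

Take an isometry $\nu:E\to ZX$ and put $w=u_E(\nu^*\otimes1)$. Call its bottom legs $Z,a,b$ and its top legs $1,2,3$. The top legs are pairwise independent, and $b$ is joined to $1$. The leg $a$ is independent of:

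- $Z$, because $\psi(E)-\psi(Z)\to1$;
- $b$, and hence $1$, by (3.1), because $\|w(1\otimes e)\|^2\le d(Z)$;
- $3$, by Lemma 3.6(3).

So $a$ is joined to $2$, and then $Z$ is joined to $3$. Thus $w$ is a crossing, and Lemma 4.4 applies. ∎

## 5. Skein relations

### 5.1. Diagrams

Assume in this section that we are not in case (B). Then there are $j\in\{2,3\}$, an invertible object $F$, and a unitary crossing $v:f_j\to Ff_j$ in each shading. Here $F=1$ in the case of Proposition 4.3, and $F$ has order two otherwise. In both cases, legs lying in $f_j$ are pairwise independent, and $v$ carries each leg to the opposite one.

Let $\widetilde{\mathscr P}_k$ be the orthogonal sum of the spaces $\hom(G,X^{2k})$, where $G$ runs over the set $\{1,F\}$. This space is Temperley-Lieb for $k<j$. For $k=j$ it is spanned by Temperley-Lieb and one uncappable vector $w$. When $F\ne1$, both statements follow by decomposing $X^k$ and $FX^k$, using $FX\not\cong X$.

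We normalize $w$ so that $\|w\|=\|v\|$. In each shading, up to a phase, $\|w-v\|_\infty\to0$.

The unitary $FX\cong XF$ and its rotations allow an $F$-line to cross strings. Since $\psi(F)\to0$, doing so does not affect limiting correlations.

A *diagram* will mean a planar diagram with vertices $w$, whose $F$-legs are cancelled in pairs, with at most one led to the boundary. Rerouting the $F$-lines changes a diagram only by a nonzero scalar, because the uncappable part of $\hom(F,X^{2j})$ is one dimensional.

Let $\mathscr Q$ be the span of the diagrams with no $F$-leg on the boundary. It is a planar $*$-subalgebra of $\mathscr P$.

### 5.2. Generation

**Definition 5.1.** Let $U$ be a simple leg and $M$ a product of legs. A *step* is a partial isometry $\sigma:UM\to M'U$, with initial projection $\pi$, such that:

1. $\sigma$ carries $U$ to $U$;
2. whenever the legs $U,M$ of a box lie in $\pi$, the leg $U$ is independent of each leg of $M$.

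Let $x=x_0$ be a box whose legs begin with $U,M,\dots,M$. Obtain $x_{t+1}$ from $x_t$ by moving $U$ past the next copy of $M$ with $\sigma$. We call $(1-\pi)x_t$ the $t$th *contraction* of $x$.

**Lemma 5.2.** *Suppose the first $r$ contractions are $o(\|x\|)$. Then in $x$ the leg $U$ is independent of all legs of the first $r$ copies of $M$. Its correlations with the remaining legs are those in $x_r$, up to $o(1)$.*

*Proof.* Apply Lemma 4.1 and condition (2) successively to $x_0,\dots,x_{r-1}$. ∎

For $j=2$, the map $\sigma=v$ is a step, with $U=M=X$ and $\pi=f_2$.

For $j=3$, take $U=X$, $M=X^2$ and $\pi=f_2\otimes1$. Write $\pi=f_3+\iota\iota^*$, where $\iota:X\to X^3$ is a Temperley-Lieb isometry with $\iota\approx1\otimes\delta^{-1/2}\cup$. Put
$$\sigma=v+\theta,\qquad\theta=(\delta^{-1/2}\cup\otimes1)\,\iota^*.$$
The two terms have orthogonal ranges, in $X^3$ if $F=1$ and in $(1\oplus F)X^3$ otherwise.

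On $\iota\iota^*$, condition (1) follows from $B_1\iota\approx\iota B_X$. On $f_3$ it follows from the property of $v$, since $\|\theta B_1\|^2=\delta=o(\delta^3)$.

For condition (2), legs $1,2$ lie in $f_2$ and so are independent. Legs $1,3$ are independent on $f_3$. They are also independent on $\iota\iota^*$, where leg $3$ is joined to leg $2$. Thus $\sigma$ is a step.

In both cases $1-\pi$ is a Jones projection. So a contraction amounts to capping the moving leg with the next leg. Mirror images give steps in the anticlockwise direction.

**Theorem 5.3 (Generation).** *For each fixed $k$, eventually $\widetilde{\mathscr P}_k$ is spanned by diagrams. In particular $\mathscr Q_k=\mathscr P_k$.*

*Proof.* We use induction on $k$. Suppose $0\ne x\in\hom(G,X^{2k})$ is orthogonal to all diagrams. Move its first leg clockwise until it is next to the last leg. Count the final cap as a contraction too.

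Pairing a contraction with a diagram is the same as pairing $x$ with a combination of diagrams. So all contractions vanish by induction. By Lemma 5.2 and (3.1), the first leg is independent of all others. This contradicts (2.2). ∎

### 5.3. The Yang-Baxter and Thurston relations

**Theorem 5.4 (Yang-Baxter relation).** *Let $j=2$. Eventually $\widetilde{\mathscr P}_3$ is spanned by either one of the two triangles, together with the diagrams with at most two vertices.*

*Proof.* Suppose $x\ne0$ is orthogonal to one triangle and to all diagrams with at most two vertices. We may assume $x\in\hom(G,X^6)$ for a single $G$. Contract leg $1$ clockwise with legs $2,3,4$, and anticlockwise with legs $6,5$.

The results lie in $\widetilde{\mathscr P}_2$, which is spanned by diagrams with at most one vertex. The contractions with legs $2,3,6,5$ use at most one copy of $v$, so they vanish.

The contraction with leg $4$ uses two copies of $v$. It is orthogonal to Temperley-Lieb, and its pairing with $w$ is a multiple of the pairing of $x$ with a triangle. Shifting the numbering of the legs by one exchanges the two triangles. So we may number the legs so that this contraction vanishes as well.

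By Lemma 5.2, leg $1$ is independent of all other legs. This contradicts (2.2). ∎

For $j=3$ we first have to determine a phase. Whenever $n\ge3$, put $Y=f_2$, and let $\tau:Y\to Y^2$ be the Temperley-Lieb isometry. Thus $\tau\approx1\otimes\delta^{-1/2}\cup\otimes1$. For $s\in\operatorname{End}(Y^2)$, let $s_i$ denote $s$ on factors $i,i+1$ of a power of $Y$.

**Lemma 5.5.** *Let $s\in\operatorname{End}(Y^2)$ satisfy $\|s\|\sim d(Y)$ and $\|s\|_\infty,\|\rho(s)\|_\infty\le1+o(1)$. Suppose that*
$$s_2s_1(1\otimes\tau)\approx\lambda\,(\tau\otimes1)s,\qquad\rho(s)\approx\omega s,\tag{5.1}$$
*with $|\lambda|=|\omega|=1$. Then $\omega\to1$.*

*Proof.* See Appendix A.1. ∎

**Theorem 5.6 (Thurston's relation).** *Let $j=3$. Let $L\subset\mathscr P_4$ be spanned by the diagrams in $\mathscr P_4$ with at most one vertex. Eventually $\rho(y)-y\in L$ for all $y\in\mathscr P_4$, in both shadings.*

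*Proof.* Let $D=(1\otimes w)(w\otimes1)\in\operatorname{End}(X^4)$, with the $F$-legs cancelled. We first show that $\rho(D)\approx D$.

By Lemma 4.1, $\|D\|\sim\delta^2$, and $D$ is a pairing that exchanges the strings $1,2$ with the strings $3,4$. Any pairing $y$ with the same matching is asymptotically a multiple of $D$. Indeed, by Lemma 4.1, $D^*y$ has asymptotically the same norm as $y$ and commutes asymptotically with each $B_i$. By Lemma 3.4 it is asymptotically a scalar, and $y\approx DD^*y$.

This matching is invariant under $\rho$. So $\rho(D)\approx\omega D$ with $|\omega|=1$.

Let $s\approx D$ be the compression of $D$ to $Y^2$. Up to a phase, $\rho(D)=(w\otimes1)(1\otimes w)$. So $s$ satisfies the norm bounds of Lemma 5.5.

By Lemma 4.1, $s_2s_1(1\otimes\tau)$ is a pairing in which the top strings $2,3$ are joined. By (3.1) these are asymptotically a cup. Removing the cup leaves a pairing with the matching of $D$. This proves (5.1), and Lemma 5.5 gives $\rho(D)\approx D$. The argument applies in both shadings, and hence to all rotations of $D$.

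Now $\rho$ is unitary on $\mathscr P_4$, it preserves $L$, and $\rho^4=1$. Suppose $x\perp L$ is a unit eigenvector with eigenvalue different from $1$. Then $\langle x,D'\rangle=o(\|D'\|)$ for every rotation $D'$ of such a diagram $D$.

The contractions of leg $1$ with legs $2$ and $8$ vanish, since $x\perp L$. The clockwise contraction with leg $4$ is orthogonal to Temperley-Lieb, so it is a multiple of $w$. Its norm is $|\langle x,D'\rangle|/\|w\|$, where $D'$ is a multiple of a rotation of $D$ with $\|D'\|=O(\|w\|)$. So it tends to zero. The same holds for the anticlockwise contraction with leg $6$.

By Lemma 5.2, leg $1$ is independent of all others, a contradiction. Thus $\rho$ is the identity on $L^\perp$. ∎

### 5.4. Even parts

Suppose $F\ne1$. Since $F$ fixes the simple object $f_j$, the associator on $\{1,F\}$ is trivial. We use $FX\cong XF$ to match the isomorphisms $F^2\cong1$ in the two shadings.

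Passing an $F$-line across all the $X$-legs of $w$ induces a scalar $\kappa$ on $F\otimes F$. Since $F^2\cong1$, we have $\kappa^2=1$. Declare the crossing of two $F$-lines to be $\kappa$ times the identity. Then $F$-lines pass freely across all diagrams. So $F$ is central in the subcategory generated by $w$, with self-braiding $\kappa$.

If $\kappa=1$, we can erase the $F$-lines by de-equivariantization [DGNO10]. The diagrams, with and without a boundary $F$-leg, then span a subfactor planar algebra $\widetilde{\mathscr Q}$ generated by $w$. It has an automorphism $w\mapsto-w$, with fixed points $\mathscr Q$.

If $\kappa=-1$, the same construction is fermion condensation [ALW19]. It gives a planar superalgebra $\widetilde{\mathscr Q}$ generated by the odd box $w$, with even part $\mathscr Q$. Together with the relation of Theorem 5.4 or Theorem 5.6, this is the meaning of type (7).

## 6. Symmetric groups

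Assume (B). In this section $X$ is the string to the right of $E$, and $\overline X$ is its dual. Let $A=\overline XX=1\oplus Y$, and let $\mathsf m:A^2\to A$ be the multiplication given by the middle cap. We have
$$XY=X\oplus f_3,\qquad EX\cong f_3,\qquad\overline XE\cong\overline{f_3},\qquad Y^2=1\oplus Y\oplus f_4.$$

**Lemma 6.1.** *On each summand of $f_4\subset Y^2$ we have $\psi\to4$ and $d\asymp\delta^4$. The traceless part of $\operatorname{End}(f_4)$ is a line $\mathbb Cw$, and opposite $Y$-legs of $w$ are joined.*

*Proof.* Take a box whose legs $1,\dots,4$ lie in $f_4$, and attach $u_E^*$ to legs $2,3,4$. Since $\psi(\overline XE)\to3$ and $\psi(E)\to2$, leg $1$ is independent of $E$. By (B) and (2.4), this says that $c(1,3)+c(1,4)\to0$ in the original box.

With Lemma 3.6(1), all four legs are pairwise independent. So $\psi\to4$, and Lemma 3.5 gives the dimensions.

Lemma 3.4 now applies with $U=Y$. A traceless element of $\operatorname{End}(f_4)$ is uncappable. So its adjacent $Y$-legs are independent, and opposite ones are joined. Apply Lemma 4.2. ∎

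**Proposition 6.2.** *There is a unitary $s\in\operatorname{End}(Y^2)$ with $s=s^*=\rho(s)$ and $\mathsf ms=\mathsf m$. Temperley-Lieb morphisms pass through $s$ along either strand.*

*Proof.* We use Ocneanu's biunitary connection at the vertex $E$. Let $u_1:XY\to X$ be the positive multiple of the cap that is a coisometry. Then
$$u=u_1\oplus u_E^*:XY\to(1\oplus E)X$$
is unitary.

Bend its two $X$-legs to obtain $u':Y\overline X\to\overline X(1\oplus E)$. The two components of $u'$ map onto the simple objects $\overline X$ and $\overline XE$. Their trace norms are unchanged by bending, so they are coisometries. These are the two summands of $Y\overline X$. Hence $u'$ is unitary.

Put
$$s=(1\otimes u^*)(u'\otimes1):YA\to AY.$$
Since $u$ and $u'$ are both unitary, cups and caps in the strings of $A$ pass through these crossings. So all Temperley-Lieb morphisms do. In particular $s$ restricts to a unitary on $Y^2$, and
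$$s_2s_1(1\otimes\tau)=(\tau\otimes1)s.$$
Passing a cup through $s$ shows that $s^*$ is $\rho(s)$ or $\rho^{-1}(s)$. Since $\rho^2$ is a $*$-anti-automorphism, both rotations are unitary.

The cap in $\mathsf ms$ kills the $E$-component of $u^*$. The remaining component gives $\mathsf ms=\mathsf m$. Thus $s$ is the identity on $1\oplus Y\subset Y^2$. By rotation, $tr(s^*)=d(Y)$. Therefore
$$s=(1-f_4)-f_4/d(f_4)+aw\tag{6.1}$$
for a scalar $a$, and $s\approx aw$.

We have $\rho(w)=\omega w$ with $\omega^4=1$. By Lemma 5.5, eventually $\omega=1$. So $s$ and $s^*=\rho^{\pm1}(s)$ have the same $w$-component. The remaining part of (6.1) is self-adjoint. Hence $s=s^*=\rho(s)$. Taking adjoints gives naturality along the other strand. ∎

Extend $s$ to $A^2$ by letting the unit summand cross trivially. Then
$$s^2=1,\qquad\mathsf ms=\mathsf m,\qquad\mathsf m_1s_2s_1=s\,\mathsf m_2,\qquad\mathsf m_2s_1s_2=s\,\mathsf m_1.\tag{6.2}$$
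By Lemma 6.1, $sf_4$ carries each $Y$-leg to the opposite one. It is a step with $U=M=Y$ and $\pi=f_4$. Its contractions are given by $\mathsf m$.

**Theorem 6.3 (Yang-Baxter equation).** *Eventually $s_1s_2s_1=s_2s_1s_2$.*

*Proof.* It suffices to work on $Y^3$. Put $\Delta=s_1s_2s_1$ and $\nabla=s_2s_1s_2$. Suppose $x=\Delta-\nabla\ne0$.

By (6.2),
$$\mathsf m_1\Delta=s\,\mathsf m_2=\mathsf m_1\nabla,\qquad\mathsf m_2s_1\Delta=\mathsf m_2s_1=\mathsf m_2s_1\nabla.$$
So the first two contractions of $x$ vanish. Since $\rho$ exchanges $\Delta$ and $\nabla$, this holds starting from any leg. By Lemma 5.2, legs at distance one or two are independent. Hence opposite legs are joined.

Also $\mathsf m_1s_2s_1x=s\,\mathsf m_2x=0$. So Lemma 4.1 applies to each of the three factors of $\Delta$ acting on $x$. It follows that $\Delta x$ commutes asymptotically with each $B_i$. By Lemma 3.4, $x\approx c\Delta$ for a scalar $c$.

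Rotating gives $-x\approx c\nabla$, and so $\nabla\approx-\Delta$. This is impossible by Appendix A.2. ∎

**Theorem 6.4.** *Eventually $\delta^2$ is an integer $N$, and the planar algebra $\mathscr Q$ generated by $s$ is that of $S_{N-1}\subset S_N$, up to duality. For each fixed $k$, eventually $\mathscr Q_k=\mathscr P_k$.*

*Proof.* By Proposition 6.2 and Theorem 6.3, $s$ is a symmetry for which $A$ is a special commutative Frobenius algebra of dimension $t=\delta^2$. These are the defining relations of the partition category with parameter $t$ [Com20].

In that category, the vector expressing that $k$ points are distinct has squared norm $t(t-1)\cdots(t-k+1)$. Positivity for all $k$ forces $t$ to be an integer $N$. The image of the partition category is its quotient by null vectors. This is the planar algebra of $S_{N-1}\subset S_N$ [Jon94].

For the last assertion we use induction on $k$. Since $A=1\oplus Y$, it suffices to consider $x\in\hom(1,Y^k)$ orthogonal to $\mathscr Q_k$. Its contractions are orthogonal to $\mathscr Q_{k-1}$, so they vanish. Lemma 5.2 and (2.2) force $x=0$. ∎

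## 7. Classification

*Proof of Theorem 1.3.* Take the sequence of §2.4. By Propositions 4.3 and 4.5, a subsequence falls under Section 5 or Section 6.

In Section 6, Theorem 6.4 gives type (2).

In Section 5, Theorem 5.3 gives $\mathscr Q_k=\mathscr P_k$ for $k\le m$. There are four cases.

- Suppose $F=1$ and $j=2$. By Theorems 5.4 and 2.1, $\mathscr Q$ is Bisch-Jones, BMW or $\mathscr C^N$. The first is excluded by $\eta<1$. This gives type (4) or (5).
- Suppose $F=1$ and $j=3$. Since $\delta>2$, Theorems 5.6 and 2.2 give type (3).
- Suppose $F\ne1$ and $\kappa=1$. The same theorems apply to $\widetilde{\mathscr Q}$. For $j=2$, the automorphism $w\mapsto-w$ exchanges the two nontrivial minimal 2-box projections. So $k_\pm=(\delta^2-1)/2$, and (1.1) excludes Bisch-Jones. This gives type (6).
- Suppose $F\ne1$ and $\kappa=-1$. This is type (7).

Each case contradicts the choice of the sequence. ∎

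*Proof of Corollary 1.4.* Apply Theorem 1.3 with $\eta_0=1/4$ and $m=2$, and take $K=\max(16,\varepsilon_0^{-2})$. By (1.1), $\eta\le1/4$. Since $k_\pm<\delta^2$, we also have $\delta^2>K$. Only types (4) and (5) have a 2-box space larger than Temperley-Lieb. ∎

**Remark.** Types (1) to (6) all occur with arbitrarily large index and small gap.

- The gap is zero for Temperley-Lieb and for $SU(N)$, $O(N)$ and $Sp(2N)$.
- For $S_N$, a transposition gives $\mu^2=N-2$.
- For $\mathscr C^N$, the two half-braidings $\alpha,\beta$ of [Liu15, §7] give $\mu=tr(\alpha\beta)/\delta=\delta\big(1-4\sin^2\frac{\pi}{2N+2}\big)$.
- An affine module restricts to the fixed points of an automorphism, so these have a gap at least as small.

**Remark.** The constant $1/3$ cannot be raised above $1/2$. The action of $S_N$ on unordered pairs has $\eta\to1/2$ and $\gamma\to0$, and it is not on the list.

## Appendix A. Proofs of two statements about phases

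Write $d=d(Y)$. Call $z:Y^k\to Y^{k+1}$ *spread* on its first $k$ top legs if the partial trace of $zz^*$ over the last leg has bounded operator norm. We use the same word for any morphism within $o(d^{k/2})$ of such a $z$. The definition for the last $k$ legs is symmetric.

Let $a,a'$ be morphisms with source $Y^k$, with bounded operator norms and $\|a-a'\|=o(d^{k/2})$. If $z$ is spread on $k$ legs, then attaching $a$ or $a'$ to those legs gives the same result up to $o(d^{k/2})$.

Either partial trace of $\tau\tau^*$ is the identity. So $1\otimes\tau$ is spread on its first legs, and $\tau\otimes1$ on its last legs. The property is preserved by attaching bounded morphisms to the bottom, or to the legs in question.

### A.1. Proof of Lemma 5.5

Since $\rho^2$ preserves the operator norm, we may take $\rho$ clockwise. Put $t=\rho(s)$. Rotating the first relation of (5.1) by a quarter turn gives
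$$t_1t_2(\tau\otimes1)\approx\lambda(1\otimes\tau)t.$$
Both sides have norm $\sim d$, and $\|t\|_\infty\le1+o(1)$. Hence
$$t_2(\tau\otimes1)\approx\lambda\,t_1^*(1\otimes\tau)t,$$
which is spread on legs $1,2$. We may therefore substitute $\omega s$ for $t$, and obtain
$$s_1s_2(\tau\otimes1)\approx\lambda'(1\otimes\tau)s,\qquad\lambda'=\lambda\overline\omega.\tag{A.1}$$
Moreover $s_2(\tau\otimes1)$ is spread on legs $1,2$. In the same way, (5.1) shows that $s_1(1\otimes\tau)$ is spread on legs $2,3$.

These facts justify the following two evaluations of $y=s_2s_1s_3s_2(\tau\otimes\tau)$. Using (5.1) twice and then (A.1),
$$\begin{aligned}
y&\approx\lambda\,s_2s_1(1\otimes\tau\otimes1)\,s_2(\tau\otimes1)\\
&\approx\lambda^2(\tau\otimes1\otimes1)\,s_1s_2(\tau\otimes1)\\
&\approx\lambda^2\lambda'(\tau\otimes\tau)s.
\end{aligned}$$
Using (A.1) twice and then (5.1),
$$\begin{aligned}
y&\approx\lambda'\,s_2s_3(1\otimes\tau\otimes1)\,s_1(1\otimes\tau)\\
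&\approx\lambda'^2(1\otimes1\otimes\tau)\,s_2s_1(1\otimes\tau)\\
&\approx\lambda'^2\lambda(\tau\otimes\tau)s.
\end{aligned}$$
So $\lambda/\lambda'\to1$, that is, $\omega\to1$. ∎

### A.2. The sign in Theorem 6.3

Suppose $\nabla\approx-\Delta$. Put $T=s_2s_1s_3s_2$ and $z=\tau\otimes1\otimes1$. By naturality,
$$Tz=(1\otimes1\otimes\tau)s_2s_1.\tag{A.2}$$
The morphism $z$ is spread on legs $2,3,4$. By (A.2), $s_3s_2z=s_1s_2Tz$ is spread on legs $1,2,3$. So we may apply $\nabla\approx-\Delta$ twice:
$$Ts_3z=s_2s_1(s_3s_2s_3)z\approx-(s_2s_1s_2)s_3s_2z\approx s_1Tz.$$
Since $s_3z=zs_2$, equation (A.2) shows that the left side is $(1\otimes1\otimes\tau)\nabla$. The right side is $(1\otimes1\otimes\tau)\Delta$. Thus $\nabla\approx\Delta$, a contradiction. ∎
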